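# Anticanonical curves on non-commutative del Pezzo surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Sklyanin plane and the Sklyanin quadrics each contain a commutative anticanonical curve, cut out by a normal element of the homogeneous coordinate ring. We show that the existence of such a curve is forced by homological properties alone. Let $X=\operatorname{Proj}A$ be a smooth non-commutative del Pezzo surface whose function division ring is not finite over its center. Then $X$ contains only finitely many commutative curves, they carry all but finitely many of its points, and a positive combination of them is anticanonical up to torsion. In particular, $A$ has a normal element whose zero locus is their union. No presentation of $A$ is used, and $X$ is not assumed to have any points. The proof counts the subobjects of a generic curve in two ways: locally, and as a Chern number of a moduli space.

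## 1. Introduction

### 1.1

Artin, Tate and Van den Bergh [ATV] discovered that a quantum $\mathbb P^2$ which is not a twist of the ordinary plane contains a commutative cubic curve, the zero locus of a normal element. The Sklyanin quadrics studied by Smith and Van den Bergh [SV] contain a quartic elliptic curve in the same way; see also [VdB]. These curves are anticanonical, and most of what is known about the surfaces is deduced from them.

In those cases the curve can be computed from the defining relations. For more general surfaces, as in [Ra] and [RSS], it is part of the input. This paper proves that it always exists on a del Pezzo surface that is not birationally PI.

### 1.2

Let $k$ be an uncountable algebraically closed field of characteristic zero. Let $A$ be a connected graded $k$-algebra that is a domain and is generated in degree one. We call $X=\operatorname{Proj}A$ a *smooth del Pezzo surface* if

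1. $A$ is a maximal order, and $A\otimes R$ is noetherian for every commutative noetherian $k$-algebra $R$;
2. $A$ is Artin–Schelter Gorenstein of dimension three, with $\underline{\operatorname{Ext}}^3_A(k,A)\cong k(\ell)$ and $\ell>0$;
3. $A$ has the Auslander property, and $j(M)+\operatorname{GKdim}M=3$ for every non-zero finitely generated graded module $M$, where $j(M)$ is the grade;
4. $\operatorname{Ext}^3$ vanishes on $\operatorname{qgr}A$.

This is the notion of smooth projective surface in [CN], together with the maximal order condition of [StV] and the requirement that the canonical module be a negative shift of $A$. Let $D$ be the degree zero part of the graded quotient ring of $A$.

A *prime divisor* is a graded prime ideal $\mathfrak p$ with $\operatorname{GKdim}A/\mathfrak p=2$. By [AS], $\operatorname{Proj}A/\mathfrak p$ is an order on a commutative projective curve. A *point* is a simple object of $\operatorname{qgr}A$ of GK-dimension one, so fat points are included.

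**Theorem 1.1.** *Let $X=\operatorname{Proj}A$ be a smooth del Pezzo surface such that $D$ is not finite over its center.*

1. *$A$ has only finitely many prime divisors $\mathfrak p_1,\dots,\mathfrak p_s$, and $s\ge1$.*
2. *All but finitely many points of $X$ lie on one of them.*
3. *There are positive integers $e_1,\dots,e_s,j$ and a normal element $g\in A_{j\ell}$ such that*
$$gA=(\mathfrak p_1^{je_1}\cdots\mathfrak p_s^{je_s})^{**}.$$

If $E_i$ is the curve defined by $\mathfrak p_i$, part (3) says that $j(K_X+\sum e_iE_i)\sim0$. The integer $e_i$ is a local invariant, analogous to the order of vanishing of a Poisson bracket along $E_i$. The theorem applies, for example, to every cubic surface in a quantum $\mathbb P^3$ that satisfies (1), (3) and (4).

### 1.3

Artin's conjectural classification of non-commutative surfaces [Ar] rests on the expectation that a surface which is not birationally PI behaves like a quantized Poisson surface. A non-zero Poisson structure vanishes on an anticanonical divisor, and Theorem 1.1 produces that divisor for del Pezzo surfaces. We do not go on to identify $D$, so we do not prove the conjecture itself.

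The closest earlier work in this axiomatic setting is that of Chan and Nyman [CN], who construct a contraction from a given rational curve, and of Chan [Ch], who shows that a two-dimensional family of fat points forces $D$ to be PI. Both begin with objects whose existence is assumed.

### 1.4

Smith and Van den Bergh find points on a quadric as cokernels of maps between line modules [SV, Section 8]. We count such maps for an arbitrary generic irreducible curve $C$.

The number of subobjects of $C(m)$ that belong to a fixed complete family of curves is a Chern number, so it is a quasi-polynomial in $m$. Serre duality shows where this quasi-polynomial first differs from the true count, and the answer involves $K_X\cdot C$. On the other hand, the subobjects can be listed in terms of the points where $C$ meets the prime divisors. That gives a second answer, involving $\sum e_iE_i\cdot C$. Comparing the two proves the theorem.

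### 1.5

Several ingredients come from elsewhere. Detecting homomorphisms by a top Chern class of an Ext complex is the method of Ellingsrud and Strømme [ES]. The effect of Serre duality on a generating function of this kind is familiar from stable pairs [PT]. The growth argument in Section 4 is in the spirit of [SZ], Lemma 2.3 is related to [Ch], and the invariants in Section 5 are of the kind used for local skew fields in [Zh].

## 2. Preliminaries

*Throughout, $X=\operatorname{Proj}A$ is a smooth del Pezzo surface. Modules and ideals are graded.*

### 2.1. Duality

Objects are objects of $\operatorname{qgr}A$, $\pi$ is the quotient functor, and $\mathcal O=\pi A$. Unadorned Ext groups are taken in $\operatorname{qgr}A$. They are finite dimensional [AZ1], and we write $\hom$ and $\operatorname{ext}^i$ for their dimensions. Put
$$\chi(F,G)=\sum(-1)^i\operatorname{ext}^i(F,G),\qquad \lambda(F)=\chi(\mathcal O,F),\qquad \Gamma_*F=\bigoplus_mH^0(F(m)).$$
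Let $\nu$ be the Nakayama automorphism and put $F\omega=F^\nu(-\ell)$. By [NV, Theorem A.4],
$$\operatorname{Ext}^i(F,G)\cong\operatorname{Ext}^{2-i}(G,F\omega)^*.\tag{2.1}$$

An object is *zero-dimensional* if its GK-dimension is at most one. A *curve* is an object of GK-dimension two with no non-zero zero-dimensional subobject. A curve is *irreducible* if all its proper quotients are zero-dimensional.

If $N$ is zero-dimensional, then $H^i(N)=0$ for $i>0$, by hypothesis (3) and local duality. A reflexive module $G$ is a second syzygy, so (2.1) gives
$$\operatorname{Ext}^{i}(N,G)=0\quad(i\le1),\qquad \operatorname{Ext}^{i}(G,N)=0\quad(i\ge1).\tag{2.2}$$
If $G$ is torsion-free, then $G^{**}/G$ is zero-dimensional [Le].

### 2.2. Divisors

By (3), the prime divisors are the non-zero reflexive prime ideals. Since $A$ is a maximal order, they freely generate the abelian group $\operatorname{Div}A$ of reflexive two-sided fractional ideals [MR, Chapter 5]. If $\mathfrak a$ is a non-zero ideal, factoring $\mathfrak a^{**}$ gives
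$$\mathfrak a\supseteq\mathfrak p_1\cdots\mathfrak p_n\mathfrak a',\qquad \operatorname{GKdim}A/\mathfrak a'\le1,\tag{2.3}$$
where the prime divisors $\mathfrak p_i$ may be taken in any order.

**Lemma 2.1.** *If $J\in\operatorname{Div}A$, then $-\otimes_AJ$ is an auto-equivalence of $\operatorname{qgr}A$.*

**Proof.** Since $J$ is a second syzygy, $\underline{\operatorname{Ext}}^i_A(J,A)$ is finite dimensional for $i>0$. By smoothness, so is $\underline{\operatorname{Ext}}^3_A(J,M)$ for every finitely generated $M$. Dimension shifting gives the same for $\underline{\operatorname{Ext}}^1_A(J,M)$. Now $A/JJ^{-1}$ is the stable endomorphism ring of $J$, and embeds in $\underline{\operatorname{Ext}}^1_A(J,\Omega J)$. Thus $JJ^{-1}$ has finite codimension in $A$, and by symmetry so does $J^{-1}J$. ∎

We write $F\mathfrak p$ for the image of $F\otimes\mathfrak p\to F$, and say that $F$ *lies on* $\mathfrak p$ if $F\mathfrak p=0$.

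### 2.3. The numerical Grothendieck group

Let $\operatorname{Num}X$ be $K_0(X)$ modulo the kernel of $\chi$. The left and right kernels agree by (2.1). The *class* of an object means its image in this group.

**Proposition 2.2.** *$\operatorname{Num}X$ is free of finite rank, and for some $r>0$ the shift $(r)$ acts unipotently on it.*

**Proof.** There is a constant $c$ with the following property: for every finitely generated $M$ and all $m\gg0$, the groups $\operatorname{Tor}_i(M_{\ge m},k)$, $i\le2$, live in degrees $m,\dots,m+c$. This follows by comparing them with $\operatorname{Tor}_{i+1}(M/M_{\ge m},k)$. Put $G=\bigoplus_{i=0}^c\mathcal O(-i)$. Since $\operatorname{Ext}^3=0$, every sufficiently large shift of a given object is a summand, in the derived category, of a three-term complex of sums of copies of $G$.

The dg algebra $\Lambda=\operatorname{RHom}(G,G)$ has finite dimensional cohomology. Consider a twisted complex over $\Lambda$ with twisting matrix $\alpha$, and its summand defined by a homotopy idempotent $\epsilon$. By [Sh, Theorem 1], the Euler class of that summand in $HH_0(\Lambda)$ is
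$$\sum_i(-1)^i\operatorname{str}(\epsilon[\alpha|\cdots|\alpha]),$$
where the $i$th term has $i$ copies of $\alpha$. For a three-term complex the terms with $i>2$ vanish. The corresponding truncation of the Hochschild complex has finite dimensional cohomology, so the Euler classes of our summands span a finite dimensional space.

For each object $F'$, the functor $\operatorname{RHom}(F',-)$ induces a linear form on $HH_0(\Lambda)$ that sends the Euler class of $F$ to $\chi(F',F)$. As $\operatorname{char}k=0$, our summands span a finite dimensional subspace of $\operatorname{Num}X\otimes\mathbb Q$. Any finite set of classes is moved into that subspace by a shift, so the rank is finite. Pairing with finitely many objects then embeds $\operatorname{Num}X$ in a lattice.

A free resolution of $F'$ shows that $|\chi(F',F(m))|$ is bounded, for $m\gg0$, by a fixed sum of shifts of the Hilbert function of $F$. Hence the eigenvalues of the shift have absolute value at most one. They are roots of unity by Kronecker's theorem. ∎

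We fix such an $r$. Then $\chi(F',F(m))$ is a polynomial of degree less than $\operatorname{GKdim}F$ on each residue class modulo $r$. In particular, zero-dimensional objects have finite length, and $(r)$ fixes their classes. Because $A$ is generated in degree one, $\lambda(N)>0$ for every zero-dimensional $N\ne0$, and $\lambda(C(m))$ has positive slope on each residue class for every curve $C$.

For a class $F$ of rank zero, define $\deg F$ and $c(F)$ by expanding a Hilbert series at $T=1$:
$$H_F(T)=\frac{\deg F}{(1-T)^2}+\frac{c(F)}{1-T}+\cdots.$$
Then $c(F\omega)=c(F)-\ell\deg F$, and $c$ is positive on non-zero zero-dimensional objects. Hence, by (2.1),
$$\operatorname{End}C=k\quad\text{and}\quad\operatorname{Ext}^2(C,C)=0\quad\text{for every irreducible curve }C.\tag{2.4}$$
If $G$ and $G'$ are torsion-free of rank one, then $\deg([G]-[G\omega])>0$, and
$$\operatorname{Hom}(G,G')\ne0\ \Longrightarrow\ \deg([G']-[G])\ge0.\tag{2.5}$$
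If this degree is zero and $G$ is reflexive, every non-zero map $G\to G'$ is an isomorphism by (2.2).

### 2.4. A criterion for a polynomial identity

**Lemma 2.3.** *Let $K\supseteq k$ be a field. If there is a graded $A\otimes K$-module $V$, faithful over $A$, with $\dim_KV_m$ bounded, then $D$ is finite over its center.*

**Proof.** For homogeneous $a\ne0$ the set $\{m\mid V_ma\ne0\}$ is non-empty. By the Ore condition these sets have the finite intersection property, so they belong to an ultrafilter. Let $W$ be the corresponding graded ultraproduct of the shifts $V(m)$. Its components have bounded dimension over an extension field $K'$ of $K$, and no non-zero homogeneous element of $A$ kills $W_0$.

The $A$-torsion part of $W_0$ is finite dimensional over $K'$, so it is killed by a single non-zero element. Hence $W'=W/\text{torsion}$ is non-zero. Choose $i$ with $\dim W'_i$ maximal. Each non-zero $a\in A_d$ maps $W'_i$ bijectively to $W'_{i+d}$, so $D$ acts $K'$-linearly on $W'_i$. Thus $D$ is PI, and Kaplansky's theorem applies. ∎

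## 3. Families

A *family* over a quasi-projective scheme $S$ is a finitely generated graded $A\otimes\mathcal O_S$-module that is flat over $S$. We regard its fibers as objects of $\operatorname{qgr}A$. By [AZ2, Theorem E4.3], the quotients of a finitely generated module that have a given Hilbert function are parametrized by a projective scheme. We call these Quot schemes.

### 3.1. The Ext complex

**Lemma 3.1.** *For families $\mathcal C,\mathcal D$ over $S$ there is a complex of vector bundles $K(\mathcal C,\mathcal D)$, in degrees $0,1,2$, whose fiber at $z$ computes $\operatorname{Ext}^*(\mathcal C_z,\mathcal D_z)$. In particular $\hom(\mathcal C_z,\mathcal D_z)$ is upper semicontinuous, and the class of $\mathcal C_z$ is locally constant. For a fixed object $F$:*

1. *Near $z$, the complex $K(\mathcal C,F)$ has a minimal model with terms $\operatorname{Ext}^i(\mathcal C_z,F)\otimes\mathcal O_S$. The derivative of its differential is, up to sign, composition with the Kodaira–Spencer class.*
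2. *If $S$ is smooth and projective of dimension $n$, then $\int_Sc_n(-K(\mathcal C,F(m)))$ is a polynomial in $m\in r\mathbb Z$ of degree at most $n\cdot\operatorname{rank}\operatorname{Num}X$.*

**Proof.** By hypothesis (1), a family has a resolution by finite sums of modules $\mathcal V\otimes A(-i)$ with $\mathcal V$ a vector bundle. It follows that there is an $s$ such that the local cohomology of every fiber of $\mathcal D$ vanishes in degrees $\ge s$. Resolve $\mathcal C_{\ge s}$ in this way, with all $i\ge s$, and apply $\mathcal Hom(-,\mathcal D)$. This gives a complex of vector bundles that computes Ext on each fiber. By smoothness it can be truncated in degree two. Part (1) is the usual description of the connecting map over the dual numbers.

For a vector bundle $\mathcal G$ on $S$, Serre duality on $S$ gives
$$\chi\big(S,K(\mathcal C,F)\otimes\mathcal G\big)=(-1)^n\chi\big(\pi R\Gamma(S,\mathcal C\otimes\mathcal G^\vee\otimes\omega_S),\,F\big).$$
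The resolution shows that the complex $R\Gamma$ here has finitely generated cohomology over $A$. By Riemann–Roch, the Chern character of $K(\mathcal C,F)$ modulo numerical equivalence is therefore a linear function of the class of $F$. Now (2) follows from Proposition 2.2. ∎

**Lemma 3.2.** *Let $K$ be a complex of vector bundles in degrees $0,1,2$, of rank $1-n$, on a smooth projective $n$-fold. Suppose its fibers have cohomology only in degree one outside a finite set $W_0\sqcup W_2$. Suppose its minimal model is $\mathcal O\to\mathcal O^n$ in degrees $0,1$ at the points of $W_0$, and $\mathcal O^n\to\mathcal O$ in degrees $1,2$ at the points of $W_2$. Let $l_w$ be the length of the zero scheme of that map at $w$. Then*
$$\int c_n(-K)=\sum_{W_0}l_w+(-1)^n\sum_{W_2}l_w.$$

**Proof.** This is clear if $n=0$. Otherwise blow up the zero schemes. They are complete intersections, so the exceptional divisors $E_0$ and $E_2$ are $\mathbb P^{n-1}$-bundles over them. On the blow-up
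$$-[K]=[\mathcal N]+[\mathcal O(E_0)]+[\mathcal O(-E_2)]-2[\mathcal O],$$
where $\mathcal N$ is a vector bundle of rank $n-1$. Hence $c_n(-K)=(E_0-E_2)\,c_{n-1}(\mathcal N)$. Finally, $\mathcal N$ restricts to the universal quotient bundle on $E_0$ and to its dual on $E_2$. ∎

### 3.2. Deformations

Represent an object $F$ by a module $M=M_{\ge s}$ whose local cohomology vanishes in degrees $\ge s$. Then $\operatorname{Ext}^i_{\operatorname{gr}A}(M,M)=\operatorname{Ext}^i(F,F)$. Write $M$ as a quotient of a free module. At the resulting point $o$ of a Quot scheme, the Kodaira–Spencer map is onto and the obstructions lie in $\operatorname{Ext}^2(F,F)$.

Cutting transversally to the kernel of the Kodaira–Spencer map gives a *slice* $S\ni o$ with
$$T_oS\cong\operatorname{Ext}^1(F,F),\qquad\dim_oS\ge\operatorname{ext}^1(F,F)-\operatorname{ext}^2(F,F).$$
If $\operatorname{End}F=k$, then Lemma 3.1(1) shows that $o$ is an isolated point of $\{z\in S\mid\operatorname{Hom}(\mathcal C_z,F)\ne0\}$.

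### 3.3. Generic curves

Fix a countable algebraically closed field $k_0\subset k$ over which $A$ is defined. Let $\mu(F)$ be the least transcendence degree over $k_0$ of an algebraically closed field of definition for $F$. Differentiating structure constants gives a linear map
$$\kappa_F:\operatorname{Der}_{k_0}(k)\to\operatorname{Ext}^1(F,F)$$
of rank at most $\mu(F)$. It satisfies $\phi\,\kappa_F=\kappa_G\,\phi$ for every $\phi:F\to G$. If $F$ is the fiber at a $k_0$-generic point of a family over a $k_0$-variety, then $\kappa_F$ and the Kodaira–Spencer map have the same image.

We call $F$ *generic* if $\kappa_F$ is onto. If $\operatorname{Ext}^2(F,F)=0$, then $F$ is a specialization of a generic object, namely the $k_0$-generic point of its component of the Quot scheme.

Let $C$ be an irreducible curve and put $n=\operatorname{ext}^1(C,C)$. By (2.4), slices near $C$ are smooth of dimension $n$. The modules isomorphic to a member of such a slice form an open set, and the open sets arising from slices through $k_0$-points form a cover. So $C$ belongs to a slice defined over $k_0$. Hence $\mu(C)\le n$, with equality if and only if $C$ is generic.

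The next lemma gives a complete family none of whose members has an embedded point.

**Lemma 3.3.** *Let $C$ be a generic irreducible curve. There is a smooth projective $n$-fold $M$ with a family $\mathcal C$, both defined over $k_0$, such that every $\mathcal C_z$ is a curve and $C$ is the fiber at a $k_0$-generic point. The set $\{z\mid\mathcal C_z\cong C\}$ is finite, and $\mathcal C$ is a universal deformation of $C$ at each of its points.*

**Proof.** Let $L$ be an algebraically closed field of definition for $C$ of transcendence degree $n$. For $m\gg0$ we have $\lambda(C\omega(-m))<0$. By (2.1) there is then a non-split extension $0\to\mathcal O(m)\to G\to C\to0$, which we may take to be defined over $L$.

Suppose $G$ had a non-zero torsion subobject $G'$. Then $G/G'$ would be an extension of a zero-dimensional object by $\mathcal O(m)$. That extension splits by (2.2), and so the original one would split. Hence $G$ is torsion-free of rank one.

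Thus $C$ is a shift of $\pi(I/aA)$ for a right ideal $I$ and a homogeneous element $0\ne a\in I$, both defined over $L$. Let $M$ be a resolution of the $k_0$-closure of $(I,a)$ in the product of a Quot scheme and a projective space. It has dimension $n$. Because $A$ is a domain, the modules $I/aA$ form a flat family. Each is contained in $A/aA$, and so gives a curve by (2.2).

If $\mathcal C_z\cong C$, then $z$ is $k_0$-generic because $\mu(C)=n$. So the Kodaira–Spencer map at $z$ is bijective, and $z$ is isolated in the closed set where $\operatorname{Hom}(\mathcal C_z,C)\ne0$. ∎

The fibers at $k_0$-generic points will be called the *generic members* of $M$. They form one orbit under $\operatorname{Aut}(k/k_0)$. Hence each occurs the same number of times, say $d_M$, and two such families have either the same generic members or none in common.

## 4. Points

### 4.1. Points of negative self-intersection

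For points $p$ and $q$, duality gives
$$\chi(p,q)=[q\cong p]-\operatorname{ext}^1(p,q)+[q\cong p\omega],\tag{4.1}$$
where a bracket is $1$ if its statement holds and $0$ otherwise. Let $\Sigma$ be the set of points with $\chi(p,p)>0$. The fat points of self-intersection $-2$ in [SV, Section 10] are examples.

Let $\Gamma$ be the group generated by the shift and the twist by $\nu$. Its orbits in $\Sigma$ are finite. Indeed, some power $\gamma$ of each generator fixes the class of $p$. For $\nu$ this holds because all twists of a module lie in one Quot scheme. Then $\chi(p,\gamma^ip)>0$, so $\gamma^ip$ is $p$ or $p\omega$ for every $i$.

Join two orbits if there is a non-zero $\operatorname{Ext}^1$ between them. The union of the orbits in a connected component of this graph will be called a *component* of $\Sigma$.

**Proposition 4.1.** *The set $\Sigma$ is finite. Each component $\Sigma_0$ satisfies one of the following.*

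1. *For every object $F$, the quotients of $F$ with all composition factors in $\Sigma_0$ have bounded length.*
2. *There is a $\Gamma$-invariant class $\beta=\sum_{p\in\Sigma_0}b_p[p]$, with all $b_p>0$, such that $\chi(p,\beta)=0$ for all $p\in\Sigma_0$.*

**Proof.** First let $\Sigma_0$ be any non-empty finite union of orbits. Let $\mathfrak j$ be the annihilator of $\bigoplus_{p\in\Sigma_0}\Gamma_*p$. Since $\Sigma_0$ is stable under the shift, $A/\mathfrak j$ embeds in a finite sum of the modules $\Gamma_*p$. So finitely generated $A/\mathfrak j$-modules give semisimple objects with factors in $\Sigma_0$. Put $I_i=\pi(\mathfrak j^i)$ and
$$l_i=\operatorname{length}(I_i/I_{i+1})=\sum_{p\in\Sigma_0}\hom(I_i,p).$$
If $\mathfrak j$ is generated as a right ideal in degrees $\le c$, then $\mathfrak j^i$ is generated in degrees $\le ci$. Hence $l_i$ is bounded by a polynomial in $i$.

Suppose some $\beta=\sum b_p[p]$, with all $b_p>0$, satisfies $\chi(p,\beta)\le-1$ for all $p\in\Sigma_0$. By (2.1), $\operatorname{Ext}^2(I_i,p)=0$. So $\chi(I_i,\beta)\le b\,l_i$, where $b=\max b_p$. Therefore
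$$\chi(I_{i+1},\beta)\ge\chi(I_i,\beta)+l_i\ge(1+b^{-1})\chi(I_i,\beta).$$
Since $\chi(\mathcal O,\beta)>0$, the numbers $l_i$ grow exponentially. So there is no such $\beta$.

Consider the matrix of $\chi$ on the orbit sums in a finite connected subgraph. It is symmetric by (2.1), and its off-diagonal entries are $\le0$ by (4.1). By the Perron–Frobenius theorem its least eigenvalue is simple and has a positive eigenvector. The previous paragraph shows that this eigenvalue is $\ge0$. So the matrix has corank at most one, and each component has at most $1+\operatorname{rank}\operatorname{Num}X$ orbits. Points taken from distinct components are pairwise orthogonal and have $\chi(p,p)>0$, so their classes are linearly independent. Thus $\Sigma$ is finite.

Now let $\Sigma_0$ be a component. If the least eigenvalue is zero, then (2) holds. Suppose instead that the matrix is positive definite. Choose $r'$ such that $(r')$ fixes every point of $\Sigma_0$, and put $N_i=\bigoplus_{m=0}^{r'-1}(\mathcal O/I_i)(m)$. Its composition multiplicities are $\Gamma$-invariant, so $\chi(N_i,N_i)$ is at least a positive constant times $(\operatorname{length}N_i)^2$. On the other hand, $N_i$ is a quotient of a fixed object, so
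$$\chi(N_i,N_i)\le\hom(N_i,N_i)+\hom(N_i,N_i\omega)=O(\operatorname{length}N_i).$$
Hence the objects $\mathcal O/I_i$ have bounded length, which gives (1). ∎

### 4.2. Points that move

*From now on $D$ is not finite over its center.*

**Proposition 4.2.** *Every point $p\notin\Sigma$ lies on a prime divisor.*

**Proof.** A slice at $p$ has dimension at least $1-\chi(p,p)\ge1$. Let $S$ be an integral curve in it through the base point $o$, and let $V$ be the family over $S$. By Lemma 2.3, $V$ is killed by a non-zero ideal, and hence by a product $\mathfrak p_1\cdots\mathfrak p_n\mathfrak a'$ as in (2.3).

Suppose $p$ lies on no $\mathfrak p_i$. After shrinking $S$ we have $V_z\mathfrak p_i=V_z$ for all $z$ and $i$, and so $V_z\mathfrak a'=0$. Only finitely many points $q$ are killed by $\mathfrak a'$. The closed sets $\{z\mid\operatorname{Hom}(V_z,q)\ne0\}$ cover $S$, so one of them is all of $S$. Taking $z=o$ gives $q\cong p$. This contradicts the last sentence of 3.2. ∎

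## 5. The structure of $X$ along a prime divisor

### 5.1. General points

Let $\mathfrak p$ be a prime divisor and put $B=A/\mathfrak p$. By [AS], $\operatorname{qgr}B$ is equivalent to the category of coherent modules over an order on a reduced projective curve. Since $B$ is prime, the shift permutes the components of this curve transitively. Outside a finite set the curve is smooth and, by Tsen's theorem, the order is a matrix algebra. In particular, the points on $\mathfrak p$ have only finitely many classes.

Enlarge $k_0$ so that all this is defined over $k_0$. A point is *general* if it is not defined over $k_0$. A general point on $\mathfrak p$ lies over a $k_0$-generic point of the curve and has $\mu=1$. It lies on no other prime divisor defined over $k_0$.

**Lemma 5.1.**

1. *If $N$ lies on $\mathfrak p$ and $q$ is a point not on $\mathfrak p$, then $\operatorname{Ext}^*(N,q)=\operatorname{Ext}^*(q,N)=0$.*
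2. *Let $p$ be a general point on $\mathfrak p$. Then $p\omega\cong p\otimes\mathfrak p$. For every point $q$ we have $\operatorname{ext}^1(p,q)=[q\cong p]+[q\cong p\omega]$, and so $\chi(p,q)=0$.*
3. *With $p$ as in (2), if $C\otimes\mathfrak p\to C$ is injective with zero-dimensional cokernel, then $\chi(C,p)=\chi(p,C)=0$.*

**Proof.** The natural map $F\otimes\mathfrak p\to F$ is zero for $F=N$ and an isomorphism for $F=q$. Naturality and Lemma 2.1 give (1).

For $q$ on $\mathfrak p$ we have $\operatorname{RHom}(F,q)=\operatorname{RHom}_{\operatorname{qgr}B}(F\otimes^L_AB,q)$. Torsion sheaves on a smooth curve have zero Euler pairing, so (3) follows, using (2.1) for the second equality.

The homology of $p\otimes^L_AB$ is $p$ in degree zero and $p\otimes\mathfrak p$ in degree one. Hence
$$\operatorname{ext}^1(p,q)=[q\cong p]+[q\cong p\otimes\mathfrak p],\qquad\operatorname{ext}^2(p,q)=[q\cong p\otimes\mathfrak p].$$
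Comparing the second formula with (2.1) gives (2). ∎

It follows that the objects with composition factors in the $\omega$-orbit of $p$ form a direct summand of the category of zero-dimensional objects. We call it the *block* of $p$. Let $t\in\{1,2,\dots,\infty\}$ be the size of the orbit.

### 5.2. The local ring at a periodic point

Suppose $t<\infty$. By [Ga], the block is the category of finite length right modules over a basic complete algebra $R$. Let $\epsilon_i$, $i\in\mathbb Z/t$, be the idempotent corresponding to $p\omega^i$, and put $R_0=\epsilon_0R\epsilon_0$.

**Proposition 5.2.** *There is a regular normal element $y\in R$ such that $\epsilon_iy=y\epsilon_{i+1}$, $R/yR\cong k[[x]]^t$, and $Ny=N\mathfrak p$ for all $N$ in the block. Put $Y=\epsilon_0y^t$, and lift $x$ from $R_0/YR_0=k[[x]]$ to $R_0$. Then*
$$xY-Yx\equiv uY^\rho\pmod{Y^{\rho+1}}$$
*for an integer $\rho\ge2$ and a unit $u\in k[[x]]$.*

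**Proof.** Since $R$ is basic, the auto-equivalence $-\otimes\mathfrak p$ is a twist by an automorphism. Its natural map to the identity is given by a normal element $y$. The $R/yR$-modules are the objects of the block that lie on $\mathfrak p$, so $R/yR\cong k[[x]]^t$.

Let $I$ be the injective hull of $p\omega^i$ in $\operatorname{QGr}A$. The map $I\to I\otimes\mathfrak p^{-1}$ is onto. Its kernel is the injective hull in $\operatorname{QGr}B$, which is a union of objects of the block. So the map is still onto when restricted to the largest subobjects that are such unions. Dually, $y$ is regular.

The automorphism of the commutative curve induced by $-\otimes\mathfrak p^t$ is defined over $k_0$ and fixes a $k_0$-generic point. It is therefore the identity on that component. So conjugation by $Y$ is trivial on $k[[x]]$, that is, $xY-Yx\in Y^2R_0$.

Suppose $xY=Yx$, so that $R_0=k[[x,Y]]$. Regard $\epsilon_0R$ as a pro-object, and put
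$$V=\bigoplus_m\operatorname{Hom}(\mathcal O(-m),\epsilon_0R).$$
The functor $\operatorname{Hom}(\mathcal O(-m),-)$ is exact on the block, and each $\epsilon_0R\epsilon_i$ is free of rank one over $R_0$. So $V_m$ is a free $R_0$-module of rank $\sum_i\lambda(p\omega^i(m))$, which is bounded.

We claim that $V$ is faithful. Otherwise, by (2.3), it is killed by $\mathfrak p^n\mathfrak b$ for some ideal $\mathfrak b\not\subseteq\mathfrak p$. Then $\mathfrak b+\mathfrak p$ kills $\epsilon_0Ry^n/\epsilon_0Ry^{n+1}$, which has uniserial quotients of every length. These are quotients of $\mathcal O$, whereas $\pi(A/(\mathfrak b+\mathfrak p))$ has finite length. So $V$ is faithful, and $V\otimes\operatorname{Frac}R_0$ contradicts Lemma 2.3. Thus the stated congruence holds with $u\ne0$.

Let $N=\epsilon_0R/(xR+YR)$, a uniserial object of length $t$ with top $p$. Its deformations are those of the one-dimensional $R_0$-module. Its deformation ring is therefore the abelianization of $R_0$, which has the form $k[[x,Y]]/(Y^\rho(u+Yv))$.

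Suppose $u(0)=0$. Then the reduced deformation space is a curve that is singular exactly at the origin. A Quot scheme through $N$ is smooth over the deformation space. So, near $N$, the singular locus of the reduced Quot scheme consists of modules isomorphic to $N$. That locus is defined over $k_0$, so $N$, and hence $p$, is defined over $k_0$. This is a contradiction, so $u$ is a unit. ∎

The integer $\rho$ is the largest one for which $R_0/Y^\rho R_0$ is commutative. Any two general points on $\mathfrak p$ are related by a shift and an element of $\operatorname{Aut}(k/k_0)$, so $t$ and $\rho$ depend only on $\mathfrak p$. We define
$$e_{\mathfrak p}=\begin{cases}1&\text{if }t=\infty,\\ 1+t(\rho-1)&\text{if }t<\infty.\end{cases}$$

**Lemma 5.3.** *Let $t<\infty$ and $W=\epsilon_0R/xR$.*

1. *The scheme of quotients of $W$ is zero-dimensional at $W/Wy^a$. Its length there is $\binom{\rho+b-1}{b}$, where $b=\lfloor a/t\rfloor$.*
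2. *If $N=W/Wy^{t\rho}$ and $b>0$, then $N\otimes\mathfrak p^{tb}\not\cong N$.*

**Proof.** We have $W\epsilon_i=k[[Y]]y^i$ for $0\le i<t$. Right multiplication by $x$ on $W\epsilon_0=k[[Y]]$ is an operator $\theta$ with
$$\theta(Y^i)=-i\,u(0)\,Y^{i+\rho-1}+\text{higher powers of }Y.\tag{5.1}$$

(1) Let $\Lambda$ be a local artinian $k$-algebra. A submodule of $W\otimes\Lambda$ has the form $\bigoplus L_iy^i$, where $L_0\subseteq\dots\subseteq L_{t-1}$ are $R_0\otimes\Lambda$-submodules of $\Lambda[[Y]]$ and $L_{t-1}Y\subseteq L_0$. Write $a=tb+c$. In a flat deformation of $W/Wy^a$, the corank of $L_i$ is $b+1$ for $i<c$ and $b$ for $i\ge c$. This forces $L_i=L_{t-1}Y$ for $i<c$ and $L_i=L_{t-1}$ for $i\ge c$.

So we must parametrize the $\theta$-stable ideals $(P)$ of $\Lambda[[Y]]$, where
$$P=Y^b+s_1Y^{b-1}+\dots+s_b$$
and the $s_i$ are nilpotent. It is enough to require that $\theta(P)\in(P)$. Indeed, if $\theta(P)=Ph(Y)$, then $x-h(Y)$ kills $P$, and $R_0\otimes\Lambda=(x-h)(R_0\otimes\Lambda)+\Lambda[[Y]]$.

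The equations are thus the $b$ coefficients of the remainder of $\theta(P)$ on division by $P$. Give $s_i$ weight $i$. By (5.1), the initial forms of the equations are, up to a scalar, the coefficients of the remainder of $Y^\rho P'$. They have weights $\rho,\dots,\rho+b-1$. In characteristic zero $P$ divides $Y^\rho P'$ only if $P=Y^b$, so these forms vanish together only at the origin. By the weighted Bézout theorem the length is $\rho(\rho+1)\cdots(\rho+b-1)/b!$.

(2) We have $N\otimes\mathfrak p^{tb}\cong Wy^{tb}/Wy^{t(b+\rho)}$. The generator of $N$ is killed by $x$. By (5.1), no generator of $Y^bk[[Y]]/(Y^{b+\rho})$ is killed by $x$. ∎

### 5.3. Finiteness

**Proposition 5.4.** *There are only finitely many prime divisors.*

**Proof.** Suppose not. Fix a countably infinite set $\mathcal P$ of them, all defined over $k_0$.

Suppose $J\in\operatorname{Div}A$ acts trivially on $\operatorname{Num}X$. Then $\chi(\mathcal O,J)=\chi(\mathcal O,\mathcal O)=1$, and $\operatorname{Ext}^2(\mathcal O,J)=0$ by (2.1) and (2.5). So there is a non-zero map $\mathcal O\to J$, and it is an isomorphism. Thus $J=vA$ for some $v\in D$. Comparing Hilbert series gives $vA=Av$. Hence $-\otimes J$ is the twist by the graded automorphism $\gamma_J$ of $A$ given by conjugation by $v$.

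For a finite set $\mathcal S\subset\mathcal P$, consider those $J$ that act trivially on $\operatorname{Num}X$ and are supported on $\mathcal P\setminus\mathcal S$. There are non-trivial ones, because abelian subgroups of $GL_n(\mathbb Z)$ are finitely generated. Let $G_{\mathcal S}$ be the Zariski closure of the corresponding $\gamma_J$ in the linear algebraic group of graded automorphisms of $A$.

Choose $\mathcal S$ with $G_{\mathcal S}$ minimal. Take a non-trivial $J$ as above, and let $\mathfrak p$ occur in it with exponent $z\ne0$. By minimality, $\gamma_J\in G_{\mathcal S\cup\{\mathfrak p\}}$.

Let $N$ be in the block of a general point $p$ on $\mathfrak p$. Tensoring with any other prime in $\mathcal P$ fixes $N$. The stabilizer of the isomorphism class of $N$ is a constructible, hence closed, subgroup, so it contains $G_{\mathcal S\cup\{\mathfrak p\}}$. Therefore
$$N\otimes\mathfrak p^z\cong N\otimes J\cong N.$$
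Taking $N=p$ shows that $t$ is finite and divides $z$. This contradicts Lemma 5.3(2). ∎

We now fix $k_0$ so that all prime divisors and all points of $\Sigma$ are defined over it. Propositions 4.1, 4.2 and 5.4 show that the points of $X$ have only finitely many classes. Put
$$J=\prod_{\mathfrak p}\mathfrak p^{e_{\mathfrak p}}\in\operatorname{Div}A.$$
We have not yet shown that this product is non-empty.

## 6. Transversal curves

### 6.1. Subobjects of a transversal curve

Call an object *forbidden* if it is either

- a point that is not general, or
- an object of length two, lying on a prime divisor, whose factors are general points in the same $\omega$-orbit.

A forbidden object $N$ satisfies
$$\dim\operatorname{End}N>\mu(N).\tag{6.1}$$
Suppose a curve $C$ has no forbidden quotient. Then each $C/C\mathfrak p$ has finite length, since otherwise it would have a quotient defined over $k_0$. It is therefore a direct sum of general points from distinct orbits.

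An irreducible curve with no forbidden quotient will be called *transversal*. Transversality is preserved by shifts, by $\omega^{\pm1}$, and by $\operatorname{Div}A$.

It is also preserved by passing to a generic object that specializes to $C$. Quotients specialize to quotients with the same Hilbert function, so the generic object is an irreducible curve. A forbidden quotient would specialize to an object that is either forbidden or has a non-general point as a quotient.

Let $C$ be transversal. For a non-zero subobject $C'\subseteq C$, let $l(C')$ be the length at $C/C'$ of the scheme of quotients of $C$. Put
$$Z_C(T)=\sum_{C'}l(C')\,T^{\lambda(C/C')}.$$

**Lemma 6.1.** *The curve $C$ has finitely many subobjects of each colength, and they are transversal. The lengths $l(C')$ are finite. The series $Z_C$ is a rational function whose poles in $\mathbb C$ are roots of unity, and its degree is $\lambda(C)-\lambda(C\otimes J^{-1})$.*

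**Proof.** Let $p_1,\dots,p_d$ be the points that are quotients of $C$. They lie in distinct blocks. Every zero-dimensional quotient of $C$ is a direct sum of objects in these blocks, and so is every infinitesimal deformation of such a quotient. Hence $Z_C$ is a product of $d$ factors.

Let $p$ be one of the $p_i$, lying on $\mathfrak p$. The map $C\otimes\mathfrak p\to C$ is non-zero, hence injective. So the part of $C\mathfrak p^a/C\mathfrak p^{a+1}$ in the block of $p$ is the single point $p\omega^a$. It follows that $C$ has exactly one quotient of each length $a$ in this block, and that its factors are $p,p\omega,\dots,p\omega^{a-1}$. This proves the first assertion.

Put $w(a)=\sum_{i=0}^{a-1}\lambda(p\omega^i)$. The numbers $\lambda(p\omega^i)$ have period dividing $r$.

Suppose $t=\infty$. The only point of the block that is a quotient of the kernel is $p\omega^a$, and this is not a factor of the quotient of length $a$. So the tangent space to the scheme of quotients is zero. The factor of $Z_C$ is
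$$\sum_{a\ge0}T^{w(a)}=\frac{\sum_{a<r}T^{w(a)}}{1-T^{w(r)}},$$
which has degree $-\lambda(p\omega^{-1})$.

Suppose $t<\infty$. The inverse limit of the quotients is a cyclic $R$-module on which $y$ is injective with simple cokernel. After subtracting a power series in $Y$ from $x$, it is the module $W$ of Lemma 5.3. The factor of $Z_C$ is then
$$\frac{\sum_{a<t}T^{w(a)}}{(1-T^{w(t)})^\rho},$$
which has degree $-\lambda(p\omega^{-1})-(\rho-1)w(t)$.

In both cases the degree is $-\sum_{i=1}^{e_{\mathfrak p}}\lambda(p\omega^{-i})$. The points in this sum are the composition factors of $(C\otimes J^{-1})/C$ that lie in the block of $p$. ∎

### 6.2. Existence

**Proposition 6.2.** *Let $G$ be a reflexive module of rank one, defined over $k_0$, such that $\chi(G,q)=\lambda(q)$ for every point $q$. For all large $m\in r\mathbb Z$, the class $[G]-[\mathcal O(-m)]$ is a sum of classes of transversal curves and points.*

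**Proof.** *Step 1. The class contains a curve with no forbidden quotient.*

Forbidden objects have only finitely many classes. Let $N$ be any object in one of these classes. The local cohomology of $M=(\Gamma_*N)_{\ge0}$ is concentrated in $H^1_{\mathfrak m}$ and in negative degrees. The isomorphism $\operatorname{RHom}_A(M,k)\cong\operatorname{RHom}_A(R\Gamma_{\mathfrak m}M,k)$ of [Jo] then shows that $M$ is generated in degree zero. So the modules $M$ lie in finitely many Quot schemes, and the epimorphisms $G\to N$ are parametrized by a scheme of finite type.

The loci in this scheme where $G_m\to H^0(N(m))$ is not onto are closed, eventually decrease with $m$, and have empty intersection. Hence, for all large $m$,
$$H^1(G'(m))=0\quad\text{for the kernel }G'\text{ of every such epimorphism, and for }G'=G.$$

Fix such an $m\in r\mathbb Z$ and a non-zero map $\mathcal O(-m)\to G$ defined over $k_0$. Its cokernel $C_0$ is a curve, and $\chi(C_0,q)=0$ for every point $q$.

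Let $C_0'\subseteq C_0$ be a subobject whose quotient is zero or has the class of a forbidden object. Let $G'\subseteq G$ be its preimage. There is an exact sequence
$$\operatorname{Hom}(G',G\omega)\to\operatorname{Hom}(G',C_0\omega)\to\operatorname{Ext}^1(G',\mathcal O(-m)\omega).$$
The first term is zero by (2.5), and the last is dual to $H^1(G'(m))=0$. So $\operatorname{Hom}(C_0',C_0\omega)=0$. In particular $\operatorname{Ext}^2(C_0,C_0)=0$.

Let $C$ be a generic curve that specializes to $C_0$. Suppose there is an exact sequence $0\to C'\to C\xrightarrow{\phi}N\to0$ with $N$ forbidden. By properness of Quot schemes it specializes to a sequence with middle term $C_0$. Semicontinuity gives $\operatorname{Hom}(C',C\omega)=0$, that is, $\operatorname{Ext}^2(C,C')=0$. So $\operatorname{Ext}^1(C,C)\to\operatorname{Ext}^1(C,N)$ is onto.

Since $\kappa_C$ is onto and $\phi\,\kappa_C=\kappa_N\phi$, we obtain $\operatorname{ext}^1(C,N)\le\mu(N)$. But $\chi(C,N)=0$ and $\operatorname{Ext}^2(C,N)=0$, so
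$$\operatorname{ext}^1(C,N)=\hom(C,N)\ge\dim\operatorname{End}N.$$
This contradicts (6.1).

*Step 2. The irreducible factors of $C$ meet the prime divisors transversally.*

Choose a filtration $0=C^0\subset\dots\subset C^v=C$ whose factors $F_i=C^i/C^{i-1}$ are irreducible curves. Modulo zero-dimensional objects, $C\otimes\mathfrak p\to C$ is an epimorphism between objects of the same finite length, hence an isomorphism. The same therefore holds for each $F_i$.

Thus $F_i\otimes\mathfrak p\to F_i$ is injective, and $C/C\mathfrak p$ is filtered by the objects $F_i/F_i\mathfrak p$. Each of these is a direct sum of general points from distinct orbits. By (2.3) it also follows that no non-zero ideal kills $F_i$.

*Step 3. The remaining points can be removed.*

Let $\Sigma'$ be the set of points lying on no prime divisor. By Proposition 4.2 and Lemma 5.1(1), it is a union of components of $\Sigma$. We claim that the quotients of $C^i$ with factors in $\Sigma'$ have bounded length.

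Suppose this fails for a component $\Sigma_0\subseteq\Sigma'$. Take $\beta$ as in Proposition 4.1(2). Then $\chi(q,\beta)=0$ for every point $q$ of $X$.

For $q\in\Sigma_0$ we have $\operatorname{Ext}^*(C,q)=0$, by Step 1. Hence $\operatorname{Ext}^1(C^i,q)\cong\operatorname{Ext}^2(C/C^i,q)=0$, and so $\chi(C^i,q)=\hom(C^i,q)$. Therefore $\chi(C^i,\beta)>0$.

Let $F$ be any one of the factors $F_1,\dots,F_i$. Since $F$ is faithful, every non-zero subobject of $\mathcal O$ has a non-zero map to a shift of $F$. Taking kernels repeatedly gives rank one subobjects $\mathcal O=I_0\supset I_1\supset\cdots$ with
$$\chi(I_n,\beta)=\chi(\mathcal O,\beta)-n\,\chi(F,\beta).$$
But $\chi(I_n,\beta)=\chi(I_n^{**},\beta)\ge0$ by (2.2). So $\chi(F,\beta)\le0$. Summing over the factors gives $\chi(C^i,\beta)\le0$. This contradiction proves the claim.

Each $F_i$ therefore has a largest quotient with factors in $\Sigma'$. By Step 2, the kernel of the map onto it is transversal. ∎

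## 7. The canonical degree of a transversal curve

**Theorem 7.1.** *If $C$ is transversal, then $\lambda(C\otimes J^{-1})=\lambda(C\omega^{-1})$.*

**Proof.** The statement depends only on the class of $C$, so we may assume that $C$ is generic. Put
$$n=\operatorname{ext}^1(C,C),\qquad \delta=\lambda(C\omega^{-1})-\lambda(C).$$
Write $Z_C=\sum a(i)T^i$, with $a(i)=0$ for $i<0$. Let $\tilde a$ be the quasi-polynomial that agrees with $a$ for large $i$. The degree of the rational function $Z_C$ is the largest $i$ for which $a(i)\ne\tilde a(i)$. By Lemma 6.1 it suffices to prove that
$$\tilde a(-i)-a(-i)=\begin{cases}0&\text{if }i<\delta,\\(-1)^n&\text{if }i=\delta.\end{cases}\tag{7.1}$$

Throughout, $m$ is a multiple of $r$. Then $Z_{C(m)}=Z_C$, and $\lambda(C(m))=\lambda(C)+mh$ for some $h>0$. Let $\mathcal S$ consist of $C\omega^{-1}$ and the non-zero subobjects of all the $C(m)$.

*Step 1. Every $C'\in\mathcal S$ is generic and satisfies $\chi(C',C')=\chi(C',C(m))=1-n$.*

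Between two transversal curves, $\hom\le1$. Indeed, a non-zero map has only finitely many possible images by Lemma 6.1, and the image determines the map up to a scalar. So $\chi(C,C(m))\le2$ for all $m$. This is a polynomial of degree at most one in $m$, hence is constant and equal to $1-n$. The stated values of $\chi$ now follow from Lemma 5.1 and (2.1).

A subobject of a transversal curve is defined over every algebraically closed field of definition of the curve, because it has only finitely many conjugates. Conversely, if $0\ne C'\subseteq C(m)$, then $C(m)$ is a subobject of $C'\otimes J^{-b}$ for large $b$. So $\mu(C')=\mu(C)=n$, and $C'$ is generic.

*Step 2. The numbers $a(mh-i)$ are Chern numbers.*

Fix $i\le\delta$ and a large integer $m_1$. Consider the finitely many subobjects $C'\subseteq C(m)$ with $0\le m\le m_1$ and $\lambda(C')=\lambda(C)+i$. If $i=\delta$, include $C\omega^{-1}$ as well. By Lemma 3.3 there are finitely many families $(M,\mathcal C)$, all with $\lambda(\mathcal C_z)=\lambda(C)+i$, such that each of these curves is a generic member of exactly one. Put
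$$f(m)=\sum_M\frac1{d_M}\int_Mc_n\big(-K(\mathcal C,C(m))\big).$$
By Lemma 3.1, $f$ is a polynomial whose degree is bounded independently of $m_1$. We evaluate it for $0\le m\le m_1$. Every $\mathcal C_z$ is a curve of the same degree as $C$, so a non-zero map in either direction between $\mathcal C_z$ and an irreducible curve of that degree is injective.

Suppose $\operatorname{Ext}^2(\mathcal C_z,C(m))\ne0$. Then $C(m)\omega^{-1}$ embeds in $\mathcal C_z$, so
$$\lambda(C(m)\omega^{-1})\le\lambda(C)+i\le\lambda(C\omega^{-1}).$$
This forces $m=0$, $i=\delta$ and $\mathcal C_z\cong C\omega^{-1}$. At such a point $\operatorname{Hom}(\mathcal C_z,C)=0$, so the minimal model is $\mathcal O^n\to\mathcal O$. Its entries generate the maximal ideal, by Lemma 3.1(1) and the perfectness of the Serre pairing. There are $d_M$ such points. By Lemma 3.2, together they contribute $(-1)^n$ to $f(0)$.

Suppose $\operatorname{Hom}(\mathcal C_z,C(m))\ne0$. Then $\mathcal C_z$ is isomorphic to a unique subobject $C'\subseteq C(m)$, and $\lambda(C(m)/C')=mh-i$. Each such subobject occurs at $d_M$ points of exactly one $M$. At these points the minimal model is $\mathcal O\to\mathcal O^n$. Its zero scheme parametrizes the deformations of $C'$ in the family to which the inclusion extends. The family is a universal deformation of $C'$, so this is the scheme of quotients of $C(m)$ at $C(m)/C'$. Its length is $l(C')$.

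Lemma 3.2 now gives
$$f(m)=a(mh-i)+(-1)^n[\,m=0\text{ and }i=\delta\,]\qquad(0\le m\le m_1).$$

*Step 3. Interpolation.*

Restrict $m$ to the multiples of a period of $\tilde a(mh-i)$, so that this function is a polynomial. If $m_1$ is large enough, it agrees with $f$ at more values of $m$ than the degree of either polynomial. So the two are equal, and $f(0)=\tilde a(-i)$. This is (7.1). ∎

## 8. The anticanonical curve

### 8.1. Proof of Theorem 1.1

Proposition 5.4 gives the finiteness in (1), and Propositions 4.1 and 4.2 give (2). Part (3) implies $s\ge1$, because $g$ has positive degree. It remains to prove (3).

The auto-equivalences $\omega$ and $-\otimes J$ permute the finitely many classes of points. Choose $j>0$ such that their $j$th powers fix all these classes. Put
$$G_1=\pi(J^j),\qquad G_2=\mathcal O(-j\ell),\qquad \Delta=[G_1]-[G_2],$$
where $J^j$ is the power in $\operatorname{Div}A$. Then $\chi(G_1,q)=\chi(G_2,q)=\lambda(q)$ for every point $q$. In particular $\chi(\Delta,q)=0$.

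The Serre functor commutes with $-\otimes J$, and both preserve transversality. Applying Theorem 7.1 $j$ times gives
$$\chi(\Delta,C)=\lambda(C\otimes J^{-j})-\lambda(C\omega^{-j})=0$$
for every transversal curve $C$. By Proposition 6.2, for large $m\in r\mathbb Z$ the form $\chi(\Delta,-)$ vanishes on all shifts of
$$[G_1]-[\mathcal O(-m)],\qquad[G_2]-[\mathcal O(-m)],\qquad[\mathcal O]-[\mathcal O(-m)].$$
The first two give $\chi(\Delta,\Delta)=0$. The third, together with (2.1), shows that the Hilbert function of $\Delta$ is bounded. So $\deg\Delta=0$.

Each $G_i$ is the image of $\mathcal O$ under an auto-equivalence, so $\chi(G_i,G_i)=1$. Therefore
$$\chi(G_1,G_2)+\chi(G_2,G_1)=2.$$
Both $\operatorname{Ext}^2$ groups vanish, by (2.1) and (2.5). So there is a non-zero map in one direction. It is an isomorphism because $\deg\Delta=0$ and both modules are reflexive.

Reflexive modules have depth at least two, so they are recovered by $\Gamma_*$. Thus $J^j\cong A(-j\ell)$ as a right module, that is, $J^j=gA$ for some $g\in A_{j\ell}$. Finally $Ag\subseteq gA$, and the two have the same Hilbert series. So $g$ is normal. ∎

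### 8.2. Examples

On a smooth Sklyanin quadric whose translation has infinite order, the elliptic curve has $t=\infty$ and $e=1$. One may take $g$ to be the second central element of degree two, as in [SV].

For the homogenized Weyl algebra we have $\ell=3$, and the only prime divisor is the line at infinity, where $t=1$. If $ab-ba=1$, then $x=ab^{-1}$ and $Y=b^{-1}$ satisfy $xY-Yx=-Y^3$. So $\rho=e=3$, and the anticanonical curve is the triple line.

### 8.3

The proof allows any $j$ such that $\omega^j$ and $J^j$ fix the class of every point. In particular, one may take $j=1$ if the classes of all points are proportional. We do not know whether $j=1$ is always possible.
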